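\documentclass[12pt]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{corol}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{exam}[theo]{Example}

\newcommand{\GA}{\mathrm{GA}}
\newcommand{\TA}{\mathrm{TA}}
\newcommand{\EA}{\mathrm{EA}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Af}{\mathrm{Af}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Di}{\mathrm{D}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\m}{\mathfrak m}
\newcommand{\id}{\mathrm{id}}

\title{Local and Generic Tameness of Polynomial Automorphisms in Dimension Three and Higher}
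\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is proved that in every dimension $n\ge3$, over every commutative $\Q$-algebra, a locally tame polynomial automorphism is tame. For $\Q$-algebras this answers a question of Berson, Dubouloz, Furter and Maubach, and removes the stabilization from a theorem of Berson, van den Essen and Wright. The Shestakov--Umirbaev theorem is then extended from fields to Dedekind $\Q$-algebras $R$: an element of $\GA_2(R[Z])$ lies in $\TA_3(R)$ exactly when it lies in $\TA_2(L[Z])$, where $L$ is the fraction field of $R$. Both results come from an explicit set of generators for the relative elementary subgroups of $\GA_n(R)$.
\end{abstract}

\section{Automorphism groups over a ring}\label{S1}

All rings are commutative with identity. We denote by $\GA_n(R)$ the group of polynomial automorphisms of affine $n$-space over a ring $R$. Its elements are vectors $\varphi=(F_1,\ldots,F_n)$ of polynomials in $X=(X_1,\ldots,X_n)$. The product $\varphi\psi$ is the composite map $\varphi\circ\psi$, and $f(\varphi)$ means $f(F_1,\ldots,F_n)$. We put ${}^\varphi\psi=\varphi\psi\varphi^{-1}$.

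An automorphism is \emph{elementary} if it adds to one variable a polynomial in the others, which it leaves fixed. These automorphisms generate a group $\EA_n(R)$. Together with $\GL_n(R)$ they generate the \emph{tame} group $\TA_n(R)$. We write $\Af_n(R)$ for the affine group, $\Di_n(R)$ for the diagonal group, and $\E_n(R)$ for the group generated by elementary matrices.

Two simple facts will be used repeatedly. First, $\Di_n(R)$ normalizes $\EA_n(R)$, so that
\begin{equation}\label{DE}
\TA_n(R)=\Di_n(R)\,\EA_n(R)\qquad\text{if $R$ is local or Euclidean.}
\end{equation}
Second, an element of $\EA_n(R)$ that fixes the origin is a product of elementary automorphisms that fix the origin. To see this, write it as $\varepsilon_r\cdots\varepsilon_1$ with elementary factors, put $p_0=0$ and $p_i=\varepsilon_i(p_{i-1})$, and replace $\varepsilon_i$ by $\varepsilon_i(X+p_{i-1})-p_i$.

Over a field $K$ all plane automorphisms are tame (\cite{Jung}, \cite{vdK}). In characteristic zero the group $\TA_3(K)$ is also well understood, through the work of Shestakov and Umirbaev \cite{SU}, Umirbaev \cite{Um} and Wright \cite{Wr}. Much less is known about $\TA_n(R)$ when $n\ge3$ and $R$ is not a field, although these groups appear as soon as one studies automorphisms that fix a variable in dimension four. This paper gives two tests for membership in them, Theorems \ref{local} and \ref{generic}.

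\section{Tameness as a Local Property}\label{S2}

\begin{defi}
An automorphism in $\GA_n(R)$ is \emph{locally tame} if it is tame over $R_\m$ for every maximal ideal $\m$ of $R$. More generally, a vector $(F_1,\ldots,F_k)\in R[X]^k$ with $k\le n$ is \emph{locally tame} if over every $R_\m$ it extends to an element of $\TA_n(R_\m)$.
\end{defi}

The following results describe how far local tameness has been known to determine tameness.

\begin{exam}[Suslin \cite{Sus}]\label{suslin}
For $n\ge3$ the group $\E_n(R)$ is normal in $\GL_n(R)$. Moreover, a matrix in $\GL_n(R[T])$ which is the identity at $T=0$ belongs to $\E_n(R[T])$ provided it belongs to every $\E_n(R_\m[T])$.
\end{exam}

\begin{exam}[Berson, Dubouloz, Furter and Maubach \cite{BDFM}]\label{plane}
Let $R$ be a domain. Every locally tame element of $\GA_2(R)$ is tame if and only if every $2$-generated invertible $R$-module is free. Thus tameness is a local property of plane automorphisms over a principal ideal domain, but over no other Dedekind domain. The paper \cite{BDFM} ends by asking for the obstructions in higher dimension. Its method depends on an algorithm for recognizing tame automorphisms, which is not available there.
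\end{exam}

\begin{exam}[Berson, van den Essen and Wright \cite{BEW}]
A locally tame automorphism is \emph{stably} tame, that is, it becomes tame when further variables are adjoined. Likewise, the stable group $\EA_\infty(R)$ is normal in $\TA_\infty(R)$. The new variables are needed for the commutator formulas on which the proofs rest.
\end{exam}

Our first result is that over a $\Q$-algebra there are no obstructions once $n\ge3$, and no new variables are needed.

\begin{theo}\label{local}
Let $R$ be a $\Q$-algebra and let $n\ge3$. Every locally tame element of $\GA_n(R)$ is tame. More precisely, let $F\in R[X]^k$ be a locally tame vector with $F(0)=0$, and let $F^0$ be its linear part. Then $F=F^0\circ\varepsilon$ for some $\varepsilon\in\EA_n(R)$.
\end{theo}

No finiteness or regularity assumption is made on $R$. For $k=1$, the theorem says that a polynomial which is locally a tame coordinate is a tame coordinate as soon as its linear part is a row of an invertible matrix. We also obtain the unstable form of the normality theorem of \cite{BEW}.

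\begin{corol}\label{normal}
If $R$ is a $\Q$-algebra and $n\ge3$, then $\EA_n(R)$ is normal in $\TA_n(R)$, and $\TA_n(R)/\EA_n(R)\cong\GL_n(R)/\E_n(R)$.
\end{corol}

These statements are proved in \S\ref{S6}.

\section{Tame Automorphisms in Dimension Three}\label{S3}

We will use two deep theorems about $\TA_3(K)$. The first is Corollary 10 of \cite{SU}. Here the variables are called $X,Y,Z$, and $\GA_2(K[Z])$ is viewed as the subgroup of $\GA_3(K)$ that fixes $Z$.

\begin{theo}[Shestakov--Umirbaev]\label{SU}
If $K$ is a field of characteristic zero, then $\GA_2(K[Z])\cap\TA_3(K)=\TA_2(K[Z])$.
\end{theo}

The second is a presentation. For a unit $\alpha$ and a polynomial $f$ not involving $X_i$, let $\sigma_{i,\alpha,f}$ be the automorphism that replaces $X_i$ by $\alpha X_i+f$ and fixes the other variables. For $k\ne\ell$ put $\tau_{k,\ell}=\sigma_{\ell,1,X_k}\sigma_{k,1,-X_\ell}\sigma_{\ell,-1,X_k}$; this exchanges $X_k$ and $X_\ell$. Over any ring one has
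\begin{equation}\label{rels}
\begin{gathered}
\sigma_{i,\alpha,f}\,\sigma_{i,\beta,g}=\sigma_{i,\alpha\beta,f+\alpha g}\,,\\
\sigma_{i,\alpha,f}^{-1}\,\sigma_{j,\beta,g}\,\sigma_{i,\alpha,f}=\sigma_{j,\beta,g(\sigma_{i,\alpha,f})}\,,\\
\tau_{k,\ell}\,\sigma_{i,\alpha,f}\,\tau_{k,\ell}=\sigma_{i',\alpha,f(\tau_{k,\ell})}\,.
\end{gathered}
\end{equation}
In the second line $i\ne j$, and $f$ involves neither $X_i$ nor $X_j$. In the third, $i'$ is the image of $i$ under the transposition $(k\ \ell)$.

\begin{theo}[Umirbaev {\cite[Theorem 4.1]{Um}}]\label{umir}
If $K$ is a field of characteristic zero, then the generators $\sigma_{i,\alpha,f}$ and the relations \eqref{rels} form a presentation of $\TA_3(K)$.
\end{theo}

Let $H_i(R)$ be the stabilizer in $\GA_3(R)$ of the module $R\oplus RX_1\oplus\cdots\oplus RX_i$. Wright \cite{Wr} deduced from Theorem \ref{umir} that $\TA_3(K)$ is the product of $H_1(K)\cap\TA_3(K)$, $H_2(K)$ and $H_3(K)$, amalgamated along their intersections. Over any domain $R$ the groups $H_2(R)$ and $H_3(R)$ consist of tame automorphisms, while
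\[
H_1(R)=\Af_1(R)\ltimes\GA_2(R[X_1]).
\]
Theorem \ref{SU} determines the tame part of $H_1(R)$ when $R$ is a field. Our second result determines it when $R$ is a Dedekind domain.

\begin{theo}\label{generic}
Let $R$ be a Dedekind domain containing $\Q$, with fraction field $L$. Then
\[
\GA_2(R[Z])\cap\TA_3(R)=\GA_2(R[Z])\cap\TA_2(L[Z]).
\]
Consequently an element of $H_1(R)$ is tame over $R$ if and only if it is tame over $L$.
\end{theo}

Thus the denominators in a tame factorization over $L$ can always be removed, whatever its length, if the factors are allowed to move $Z$. The condition on the right can be checked by the degree reduction algorithm for plane automorphisms \cite[Proposition 1]{Fur}.

The last assertion of the theorem does not extend from $H_1(R)$ to $\GA_3(R)$. Edo and Poloni \cite{EP} found an element of $\GA_3(\C[t])$ that is tame over $\C(t)$ but is not tame at $t=0$. For automorphisms fixing $Z$, such behavior is excluded by the theorem of Furter and Kraft \cite{FK} that $\TA_2(\C[Z])$ is closed in $\GA_2(\C[Z])$. Their result concerns the individual members of a family. Theorem \ref{generic} factors the whole family at once.

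Taking $R=K[W]$ gives a result in dimension four.

\begin{corol}\label{four}
Let $K$ be a field of characteristic zero and let $\varphi\in\GA_2(K[W,Z])$. Then $\varphi\in\TA_3(K[W])$ if and only if $\varphi\in\TA_2(K[W,Z]_{\mathfrak p})$ for every height one prime $\mathfrak p$ with $\mathfrak p\cap K[W]=0$. In that case $\varphi\in\TA_4(K)$.
\end{corol}

In other words, a family of plane automorphisms parametrized by the $(W,Z)$-plane is tame in dimension four if the only curves along which it fails to be tame are parallel lines.

\begin{exam}
Let $p\in K[Y,Z]$, $q\in K[T]$ and $u=WX-p(Y,Z)$. The automorphism
\[
\left(X+\frac{p(Y+Wq(u),Z)-p(Y,Z)}{W},\ Y+Wq(u),\ Z,\ W\right)
\]
is conjugate to an elementary one by $(u,Y)\in\TA_2(K(W)[Z])$. Hence it lies in $\TA_4(K)$. For $q=T$, the choice $p=Y^2$ gives Nagata's automorphism with a spare variable, treated by Smith \cite{Sm}, and $p=YZ$ gives Anick's automorphism.
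\end{exam}

Theorem \ref{generic} and Corollary \ref{four} are proved in \S\ref{S7}.

\section{The Relative Subgroups}\label{S4}

From now on $R$ is a $\Q$-algebra and $n\ge3$. By a \emph{direction} we mean an element of $\Q^n$, and by a \emph{form} a homogeneous linear polynomial in $X_1,\ldots,X_n$ with rational coefficients. For a direction $a$, let $a^\perp$ be the space of forms vanishing at $a$, and let $R[a^\perp]$ be the subalgebra it generates. This subalgebra consists of the polynomials whose derivative along $a$ is zero.

\begin{defi}
For $f\in R[a^\perp]$, the automorphism $e_a(f)=X+fa$ is a \emph{shear} with direction $a$. Given an ideal $I$ of $R$, we say that it has \emph{level $I$} if the coefficients of $f$ lie in $I$. The shears of level $I$ generate a group $\Sh_n(I)$. Its normal closure in $\EA_n(R)$ is denoted by $\EA_n(R,I)$.
\end{defi}

Every shear is conjugate under $\SL_n(\Q)\subset\EA_n(R)$ to an elementary automorphism of the same level. So shears do lie in $\EA_n(R)$, and $\EA_n(R,I)$ is also the normal closure of the elementary automorphisms of level $I$. Direct substitution gives
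\begin{align}
e_a(f)\,e_a(g)&=e_a(f+g)&&\text{for }f,g\in R[a^\perp],\label{add}\\
e_a(f)\,e_b(f)&=e_{a+b}(f)&&\text{for }f\in R[a^\perp]\cap R[b^\perp],\label{dir}\\
{}^{e_a(f)}e_b(g)&=e_b\bigl(g(X-fa)\bigr)&&\text{for }f\in R[a^\perp]\cap R[b^\perp],\ g\in R[b^\perp].\label{conj}
\end{align}

The definition of $\EA_n(R,I)$ involves conjugation by words of arbitrary length. The next theorem, on which everything else depends, shows that one shear suffices.

\begin{theo}\label{gen}
Let $R$ be a $\Q$-algebra, $I$ an ideal of $R$, and $n\ge3$.
\begin{enumerate}
\item[\rm(a)] Fix a nonzero form $\lambda$. The group $\EA_n(R,I)$ is generated by the elements ${}^\sigma\rho$, where $\rho$ is a shear of level $I$ and $\sigma$ is a shear whose direction lies in $\ker\lambda$.
\item[\rm(b)] $\EA_n(R,I^2)\subseteq\Sh_n(I)$.
\item[\rm(c)] Let $t\in R$ be a nonzerodivisor and put $\delta=(tX_1,X_2,\ldots,X_n)$. Then, inside $\GA_n(R[1/t])$, we have $\delta^{-1}\EA_n(R,tR)\,\delta\subseteq\EA_n(R)$.
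\end{enumerate}
\end{theo}

The models for these statements are classical facts about the linear groups $\E_n(R,I)$, due to Vaserstein and Suslin \cite{VS}, Tits \cite{Tits} and van der Kallen \cite{Kal}. The linear proofs use a third index which does not occur in two given opposite elementary matrices. A nonlinear shear can involve all the variables, which is why a new variable is adjoined in \cite{Sm} and \cite{BEW}. We will instead decompose both the polynomial and the direction of a shear until an unused variable appears.

\section{Proof of Theorem \ref{gen}}\label{S5}

We begin with two lemmas. The first is the usual polarization argument (compare \cite[\S3]{BEW}).

\begin{lemma}\label{polar}
Let $b$ be a nonzero direction. Every element of $R[b^\perp]$ with coefficients in $I$ is a sum of terms $sx^k$ with $s\in I$, $x\in b^\perp$ and $k\ge0$. If $a$ is a direction not proportional to $b$, then the forms $x$ can be chosen to satisfy $x(a)=1$ and to avoid any given finite set.
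\end{lemma}

\begin{proof}
It suffices to prove the second assertion. The forms $x\in b^\perp$ with $x(a)=1$ make up an affine hyperplane of $b^\perp$. It has dimension $n-2\ge1$, so the complement $\Omega$ of a finite set is Zariski dense in it.

Let $\Lambda$ be a linear functional on the degree $k$ part of $\Q[b^\perp]$ that vanishes on $x^k$ for all $x\in\Omega$. The function $x\mapsto\Lambda(x^k)$ is a homogeneous polynomial on $b^\perp$. It vanishes on an affine hyperplane missing the origin, so it is zero. Its coefficients are nonzero multiples of the values of $\Lambda$ on monomials, and therefore $\Lambda=0$. Thus the powers $x^k$, $x\in\Omega$, span the degree $k$ part over $\Q$.
\end{proof}

Given independent forms $x,y$, call an automorphism \emph{$(x,y)$-planar} if it has the shape $X+H$ with all entries of $H$ in $R[x,y]$. Products of such automorphisms are again $(x,y)$-planar, and each of them acts on $R[x,y]$.

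\begin{lemma}\label{planar}
Let $\varphi$ and $\psi$ be $(x,y)$-planar and congruent to the identity modulo $I$. If they act in the same way on $R[x,y]$, then $\varphi\in\psi\,\Sh_n(I)$.
\end{lemma}

\begin{proof}
Let $c_1,\ldots,c_{n-2}$ be a basis of $\ker x\cap\ker y$. The hypotheses give $\varphi-\psi=\sum q_ic_i$, where each $q_i\in R[x,y]$ has coefficients in $I$. Since $\psi(X+\sum q_ic_i)=\psi(X)+\sum q_ic_i$, we have $\varphi=\psi\prod e_{c_i}(q_i)$.
\end{proof}

Let $\cM$ be the group generated by all elements ${}^\sigma\rho$, where $\sigma$ is an arbitrary shear and $\rho$ is a shear of level $I$. Then $\Sh_n(I)\subseteq\cM\subseteq\EA_n(R,I)$. Among the generators of $\cM$ are the \emph{basic} elements
\begin{equation}\label{basic}
\zeta={}^{e_a(f(y))}e_b(g(x)),\qquad x(a)=y(b)=1,\quad x(b)=y(a)=0,
\end{equation}
where $f\in R[T]$ and $g\in I[T]$ are polynomials in one variable. A basic element is $(x,y)$-planar and congruent to the identity modulo $I$. Its action on $R[x,y]$ depends only on $f$ and $g$.

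\begin{lemma}\label{key}
Fix a nonzero form $\lambda$. Then $\cM$ is generated by $\Sh_n(I)$ together with the basic elements \eqref{basic} that satisfy one of the conditions
\[
\text{\rm(i)}\ \ \lambda\in\Q y,\qquad\qquad\text{\rm(ii)}\ \ \lambda(a)=\lambda(b)=0.
\]
\end{lemma}

\begin{proof}
Let $\cM_\lambda$ be the subgroup so generated. We must prove that
\begin{equation}\label{goal}
{}^{e_a(p)}\Sh_n(I)\subseteq\cM_\lambda
\end{equation}
for every shear $e_a(p)$ with $a\ne0$. By Lemma \ref{polar}, applied to the unit ideal, we can write
\[
p=f_1(y_1)+\cdots+f_r(y_r),
\]
where $r\ge1$, $f_i\in R[T]$, and the $y_i\in a^\perp$ are nonzero and pairwise nonproportional. We prove \eqref{goal} by induction on $r$.

Consider a shear of level $I$ with direction $b$. If $b\in\Q a$, it commutes with $e_a(p)$ and there is nothing to prove. Otherwise, Lemma \ref{polar} and \eqref{add} reduce us to a shear
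\[
\rho=e_b(g(x)),\qquad g\in I[T],\quad x(a)=1,\quad x(b)=0.
\]
In this reduction we may exclude finitely many forms $x$.

\medskip
\emph{The case $r=1$.} Write $p=f(y)$. If $y(b)=0$, then ${}^{e_a(p)}\rho$ is a shear of level $I$ by \eqref{conj}. Otherwise we rescale $y$ so that $y(b)=1$. Then $\zeta={}^{e_a(p)}\rho$ is basic, and if $\lambda\in\Q y$ we are done.

Suppose $\lambda\notin\Q y$. The plane $\Q\lambda+\Q y$ meets $b^\perp$ in a line, which contains at most one form taking the value $1$ at $a$. We exclude this form. Then $x,y,\lambda$ are linearly independent, so there is a direction $c$ with $x(c)=y(c)=0$ and $\lambda(c)=1$. Put
\[
a'=a-\lambda(a)c,\qquad b'=b-\lambda(b)c,\qquad \zeta'={}^{e_{a'}(f(y))}e_{b'}(g(x)).
\]
The element $\zeta'$ is basic and satisfies (ii). By Lemma \ref{planar}, $\zeta\in\zeta'\,\Sh_n(I)\subseteq\cM_\lambda$.

\medskip
\emph{The case $r\ge2$.} We have $\Q^n=\Q a\oplus\ker x$, and $y_1,y_2$ vanish at $a$. Hence their restrictions to $\ker x$ are linearly independent. We can therefore split the direction $b\in\ker x$ as
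\[
b=b_1+b_2,\qquad x(b_i)=y_i(b_i)=0\quad(i=1,2).
\]
By \eqref{dir}, $\rho=\rho_1\rho_2$ with $\rho_i=e_{b_i}(g(x))$. By \eqref{conj}, the element $\rho_i'={}^{e_a(f_i(y_i))}\rho_i$ is again a shear of level $I$. Now
\[
{}^{e_a(p)}\rho_i={}^{e_a(p-f_i(y_i))}\rho_i',
\]
and $p-f_i(y_i)$ has only $r-1$ summands. By induction both elements ${}^{e_a(p)}\rho_i$ lie in $\cM_\lambda$, and so does their product.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}(a)]
Each of the conditions (i) and (ii) implies $\lambda(a)=0$. By Lemma \ref{key}, the elements listed in (a) therefore generate $\cM$. It remains to prove that $\cM$ is normal in $\EA_n(R)$.

By Lemma \ref{polar}, $\EA_n(R)$ is generated by the shears $\eta=e_c(h(\lambda))$, where now $\lambda$ ranges over all nonzero forms, $\lambda(c)=0$ and $h\in R[T]$. This set is closed under inversion. Fix such an $\eta$, and use the generators of $\cM$ that Lemma \ref{key} provides for \emph{this} form $\lambda$. We have ${}^\eta\Sh_n(I)\subseteq\cM$ by the definition of $\cM$. Let $\zeta$ be as in \eqref{basic}.

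If $\zeta$ satisfies (ii), then \eqref{conj} shows that ${}^\eta e_a(f(y))$ is a shear and that ${}^\eta e_b(g(x))$ is a shear of level $I$. So ${}^\eta\zeta$ is one of the defining generators of $\cM$.

If $\zeta$ satisfies (i), we may assume $\lambda=y$. Then $c=\gamma a+c'$, where $\gamma=x(c)$ and $x(c')=y(c')=0$. By \eqref{add} and \eqref{dir},
\[
{}^\eta\zeta={}^{e_{c'}(h(y))}\zeta',\qquad\text{where }\ \zeta'={}^{e_a(f(y)+\gamma h(y))}e_b(g(x))\in\cM.
\]
The shear $e_{c'}(h(y))$ and its inverse are $(x,y)$-planar and act trivially on $R[x,y]$. Lemma \ref{planar} gives ${}^\eta\zeta\in\zeta'\,\Sh_n(I)\subseteq\cM$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}(b)]
Apply (a) and Lemma \ref{key} to the ideal $I^2$. In view of \eqref{add}, it suffices to treat a basic element \eqref{basic} with $g(x)=ss'x^k$, where $s,s'\in I$. Such an element leaves a variable unused, so the commutator device of \cite{Sm} and \cite{BEW} now applies.

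Choose a direction $c$ and a form $z$ with $x(c)=y(c)=z(a)=z(b)=0$ and $z(c)=1$. Put $\sigma=e_a(f(y))$, $\rho=e_b(sz)$ and $\rho'=e_c(s'x^k)$. From \eqref{add} and \eqref{conj} we obtain
\begin{gather*}
e_b(ss'x^k)=\rho\,\rho'\rho^{-1}\rho'^{-1},\\
{}^\sigma\rho=e_a\bigl(f(y)-f(y-sz)\bigr)\,\rho,\qquad
{}^\sigma\rho'=e_c\bigl(s'(x-f(y))^k\bigr).
\end{gather*}
Both ${}^\sigma\rho$ and ${}^\sigma\rho'$ lie in $\Sh_n(I)$, and $\zeta$ is their commutator.
\end{proof}

\begin{proof}[Proof of Theorem \ref{gen}(c)]
Let $\mathcal H$ be the group of all $\varphi\in\EA_n(R)$ such that $\delta^{-1}\varphi\delta\in\EA_n(R)$. Put $\lambda=X_1$ and $a_1=(1,0,\ldots,0)$. If $\lambda(c)=0$, then $\delta^{-1}e_c(f)\delta=e_c(f(\delta))$. So $\mathcal H$ contains all shears with direction in $\ker\lambda$. Also $\delta^{-1}e_{a_1}(tg)\delta=e_{a_1}(g)$, so $\mathcal H$ contains the shears of level $tR$ with direction $a_1$.

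Any other shear of level $tR$ can be written as $e_{a_1+c}(f)$ with $\lambda(c)=0$. The linear map $\omega=e_c(X_1)$ lies in $\mathcal H$ and sends $a_1$ to $a_1+c$. Hence $e_{a_1+c}(f)={}^\omega e_{a_1}(f(\omega))$ lies in $\mathcal H$. Thus $\mathcal H$ contains all the generators given by (a).
\end{proof}

\section{Proof of Theorem \ref{local}}\label{S6}

Theorem \ref{gen}(b) lets us clear denominators without adding variables. After that, the patching argument of Quillen \cite{Q} and Suslin \cite{Sus} applies. Its use with rescaled polynomial maps goes back to \cite{BCW} and \cite{BEW}. We write $A_s$ for $A[1/s]$.

\begin{lemma}\label{dilate}
Let $A$ be a $\Q$-algebra and $s\in A$. Let $\psi(T)\in\EA_n(A_s[T])$ satisfy $\psi(0)=\id$. Then there are $m\ge0$ and $\chi(T)\in\EA_n(A[T])$ such that $\chi(0)=\id$ and the image of $\chi(T)$ over $A_s$ is $\psi(s^mT)$.
\end{lemma}

\begin{proof}
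Split each elementary factor $e_a(f)$ of $\psi$ as $e_a(f|_{T=0})\,e_a(f-f|_{T=0})$. The first parts have product $\psi(0)=\id$, so $\psi\in\EA_n(A_s[T],(T))$. If $U$ is a new indeterminate of the coefficient ring, it follows that $\psi(TU^2)\in\EA_n(A_s[T,U],(U^2))$. By Theorem \ref{gen}(b),
\[
\psi(TU^2)=\prod_i e_{c_i}(Ug_i),\qquad g_i\in A_s[T,U][c_i^\perp].
\]
Substitute $U=s^j$, with $j$ large enough to clear the denominators of all the $g_i$. Each factor then lifts to a shear over $A[T]$. The product $\chi_1(T)$ of these lifts has image $\psi(s^{2j}T)$, and we take $\chi(T)=\chi_1(T)\chi_1(0)^{-1}$.
\end{proof}

For a polynomial map $G$ with $G(0)=0$, put $G^T=T^{-1}G(TX)$. This is polynomial in $T$, so any element of a coefficient ring may be substituted for $T$. We have $G^1=G$ and $(G\circ G')^T=G^T\circ G'^T$, and $G^0$ is the linear part of $G$. By the second remark of \S\ref{S1}, if $\varepsilon\in\EA_n(A)$ fixes the origin, then $\varepsilon^T\in\EA_n(A[T])$.

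\begin{proof}[Proof of Theorem \ref{local}]
Let $F$ be as in the theorem, let $S,T$ be indeterminates, and put
\[
J=\{\,r\in R\mid F^{S+rT}=F^S\circ\chi\ \text{ for some }\chi\in\EA_n(R[S,T])\,\}.
\]
Replacing $T$ by $r'T$ shows that $RJ\subseteq J$. If $r,r'\in J$, with corresponding automorphisms $\chi,\chi'$, then
\[
F^{S+(r+r')T}=F^{S+rT}\circ\chi'(S+rT,T)=F^S\circ\chi(S,T)\,\chi'(S+rT,T).
\]
So $J$ is an ideal. We show that it is contained in no maximal ideal $\m$.

Over $R_\m$, extend $F$ to a tame automorphism. Subtracting constants from the added components, we may assume that this automorphism fixes the origin. By \eqref{DE} we then have $F=\ell\circ\varepsilon$ over $R_\m$, where $\ell$ is a linear map and $\varepsilon$ is a product of elementary automorphisms fixing the origin. Only finitely many coefficients are involved, so such an equation already holds over $R_s$ for some $s\notin\m$. Over $R_s[S,T]$ it gives
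\[
F^{S+T}=F^S\circ\psi(T),\qquad\text{where }\psi(T)=(\varepsilon^S)^{-1}\varepsilon^{S+T}.
\]
Apply Lemma \ref{dilate} with $A=R[S]$ to obtain $m$ and $\chi$. The vector $F^{S+s^mT}-F^S\circ\chi(T)$ is divisible by $T$. It vanishes over $R_s$, so it is annihilated by some power $s^j$. It therefore becomes zero when $T$ is replaced by $s^jT$. Hence $s^{m+j}\in J$, and $J\not\subseteq\m$.

Thus $1\in J$. Setting $S=0$ and $T=1$ gives $F\in F^0\circ\EA_n(R)$. The first assertion of the theorem is the case $k=n$, after composing with a translation.
\end{proof}

\begin{proof}[Proof of Corollary \ref{normal}]
An elementary automorphism is a product of a translation, an element of $\E_n(R)$, and an elementary automorphism that fixes the origin and has identity linear part. Conjugate these by an element of $\GL_n(R)$. The first remains a translation. The second remains in $\E_n(R)$ by Suslin's theorem (Example \ref{suslin}). The third becomes a tame automorphism fixing the origin with identity linear part, which lies in $\EA_n(R)$ by Theorem \ref{local}.

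Hence $\EA_n(R)$ is normal, and $\TA_n(R)=\GL_n(R)\EA_n(R)$. By the chain rule, the Jacobian matrix at the origin of any element of $\EA_n(R)$ lies in $\E_n(R)$. So $\GL_n(R)\cap\EA_n(R)=\E_n(R)$.
\end{proof}

\section{Proof of Theorem \ref{generic}}\label{S7}

The left side of the asserted equality is contained in the right by Theorem \ref{SU}, applied to $L$. That theorem also settles the case $R=L$. For the other inclusion, Theorem \ref{local} allows us to replace $R$ by a discrete valuation ring $\cO$ containing $\Q$. Let $t$ be a uniformizer, let $K=\cO/t\cO$, and denote reduction modulo $t$ by a bar.

We first identify the kernel of reduction. This is where Umirbaev's presentation is used.

\begin{lemma}\label{kernel}
Let $\Delta\subset\Di_3(\cO)$ be the group of diagonal matrices congruent to the identity modulo $t$. The kernel of $\TA_3(\cO)\to\TA_3(K)$ is $\EA_3(\cO,t\cO)\,\Delta$.
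\end{lemma}

\begin{proof}
Diagonal matrices normalize $\EA_3(\cO)$ and permute the elementary automorphisms of level $t\cO$. By \eqref{DE}, $\EA_3(\cO,t\cO)$ is therefore normal in $\TA_3(\cO)$. The commutator of an element of $\Delta$ with an elementary automorphism is elementary of level $t\cO$. So $\Delta$ is central modulo $\EA_3(\cO,t\cO)$, and $\mathcal N=\EA_3(\cO,t\cO)\Delta$ is a normal subgroup. It is clearly contained in the kernel.

The quotient $\TA_3(\cO)/\mathcal N$ is generated by the classes of the automorphisms $\sigma_{i,\alpha,f}=\sigma_{i,1,f}\,\sigma_{i,\alpha,0}$. Such a class depends only on $i$, $\bar\alpha$ and $\bar f$. Every instance of the relations \eqref{rels} over $K$ lifts to an instance over $\cO$. By Theorem \ref{umir}, these classes thus define a surjective homomorphism $\TA_3(K)\to\TA_3(\cO)/\mathcal N$. Following it by reduction gives the identity of $\TA_3(K)$. Hence reduction is injective on $\TA_3(\cO)/\mathcal N$.
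\end{proof}

We now call the variables $X,Y,Z$. All maps below fix $Z$, and we omit their third component. Put
\[
\cG=\GA_2(\cO[Z])\cap\TA_3(\cO),\qquad \delta=(tX,Y),\qquad\pi=(Y,X),
\]
and let $\theta=\delta\pi\delta\pi=(tX,tY)$. The group $\cG$ contains $\pi$, $\Di_2(\cO)$ and $\EA_2(\cO[Z])$.

\begin{lemma}\label{pass}
Let $\tau=(P,Q)\in\cG$.
\begin{enumerate}
\item[\rm(a)] If $\bar P(0,Y,Z)=0$, then $\delta^{-1}\tau\delta\in\cG$.
\item[\rm(b)] If $\bar P(0,0,Z)=\bar Q(0,0,Z)=0$, then $\theta^{-1}\tau\theta\in\cG$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The polynomial $\bar P$ is a coordinate of $K[X,Y,Z]$, hence irreducible, and it is divisible by $X$. So it is a scalar multiple of $X$. Then $K[X,Z][\bar Q]=K[X,Z][Y]$, which forces $\bar Q$ to have degree one in $Y$, with constant leading coefficient. Thus $\bar\tau$ lifts to
\[
\tau_0=(\alpha X,\ \beta Y+g(X,Z)),\qquad\alpha,\beta\in\cO^*,\quad g\in\cO[X,Z].
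\]
Both $\tau_0$ and $\delta^{-1}\tau_0\delta=(\alpha X,\beta Y+g(tX,Z))$ lie in $\cG$.

By Lemma \ref{kernel}, $\nu=\tau_0^{-1}\tau$ lies in $\EA_3(\cO,t\cO)\Delta$. Since $\delta$ commutes with $\Delta$, Theorem \ref{gen}(c) shows that $\delta^{-1}\nu\delta\in\TA_3(\cO)$. This automorphism fixes $Z$, so it lies in $\cG$.

(b) By Theorem \ref{SU}, $\bar\tau\in\TA_2(K[Z])$. It fixes the origin of the plane over $K[Z]$. By the remarks of \S\ref{S1}, it is a product of an element of $\Di_2(K)$ and elementary automorphisms fixing that origin. Lift the factors to automorphisms of the same kind over $\cO[Z]$, and let $\tau_0$ be their product. If $f(0,Z)=0$, then
\[
\theta^{-1}(X+f(Y,Z),\,Y)\,\theta=(X+t^{-1}f(tY,Z),\,Y)\in\cG,
\]
and likewise with $X$ and $Y$ exchanged. Hence $\theta^{-1}\tau_0\theta\in\cG$.

The element $\nu=\tau_0^{-1}\tau$ of $\cG$ is congruent to the identity, so $\nu_1=\delta^{-1}\nu\delta$ lies in $\cG$ by (a). The second component of $\nu_1$ is congruent to $Y$. We may therefore apply (a) to $\pi\nu_1\pi$, which gives $\theta^{-1}\nu\theta\in\cG$.
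\end{proof}

For $r\ge0$, let $\cP_r$ be the set of endomorphisms of the shape
\[
\tau_0\,\delta\,\tau_1\,\delta\cdots\delta\,\tau_r\qquad(\tau_i\in\cG),
\]
and let $\cP$ be the monoid $\bigcup_r\cP_r$. The Jacobian determinant of an element of $\cP_r$ is a unit times $t^r$. The next lemma shows that $\cP$ is closed under dividing a component by $t$. The idea of removing one factor $t$ at a time is familiar from Sathaye's work \cite{Sat} on planes over discrete valuation rings.

\begin{lemma}\label{divide}
If the first component of $\psi\in\cP_r$ is divisible by $t$, then $r\ge1$ and $\delta^{-1}\psi\in\cP_{r-1}$.
\end{lemma}

\begin{proof}
An element of $\cP_0$ reduces to an automorphism, so $r\ge1$. We use induction on $r$. Write $\psi=\tau\delta\psi'$ with $\tau=(P,Q)\in\cG$ and $\psi'=(F,G)\in\cP_{r-1}$. The hypothesis says that
\begin{equation}\label{vanish}
\bar P(0,\bar G,Z)=0.
\end{equation}
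If $\bar P(0,Y,Z)=0$, then $\delta^{-1}\psi=(\delta^{-1}\tau\delta)\psi'$ lies in $\cP_{r-1}$ by Lemma \ref{pass}(a).

Otherwise \eqref{vanish} shows that $\bar G\in K[X,Y,Z]$ is algebraic over $K[Z]$, whence $\bar G\in K[Z]$. Lift it to $g\in\cO[Z]$. The translation $\mu=(X,Y+g)$ commutes with $\delta$. Replacing $\tau$ by $\tau\mu$ and $\psi'$ by $\mu^{-1}\psi'$, we may assume that $\bar G=0$.

Now the first component of $\pi\psi'\in\cP_{r-1}$ is divisible by $t$. By induction $r\ge2$ and $\pi\psi'=\delta\psi''$ with $\psi''\in\cP_{r-2}$. Thus
\[
\psi=\tau\,\delta\pi\delta\,\psi''=\tau\,\theta\,\pi\psi''.
\]
By \eqref{vanish} we have $\bar P(0,0,Z)=0$. Put $\mu'=(X,Y+Q(0,0,Z))$. Then $\mu'^{-1}\tau$ satisfies the hypothesis of Lemma \ref{pass}(b), so $\tau\theta=\mu'\theta\tau'$ for some $\tau'\in\cG$. As $\mu'$ commutes with $\delta$, we conclude that
\[
\delta^{-1}\psi=\mu'\,\pi\delta\pi\,\tau'\,\pi\psi''\in\cP_{r-1}.\qedhere
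\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{generic}]
Let $\varphi\in\GA_2(\cO[Z])\cap\TA_2(L[Z])$. We must show that $\varphi\in\cG$. Its Jacobian determinant lies in $\cO^*$, and after multiplying by an element of $\Di_2(\cO)$ we may assume that it is $1$. A diagonal matrix of determinant $1$ is a product of elementary matrices. So by \eqref{DE} we can write $\varphi=\varepsilon_m\cdots\varepsilon_1$, with each $\varepsilon_i$ elementary over $L[Z]$.

Let $\mathcal D$ be the set of maps $(t^iX,t^jY)$ with $i,j\ge0$. If $\gamma=(t^iX,t^jY)$ and $\varepsilon=(X+f(Y,Z),Y)$ with $f\in L[Y,Z]$, then
\[
\delta^N\gamma\,\varepsilon=\bigl(X+t^{N+i}f(t^{-j}Y,Z),\,Y\bigr)\,\delta^N\gamma.
\]
For large $N$ the first factor on the right lies in $\cG$. The same holds with $X$ and $Y$ exchanged. Hence, for every $\gamma\in\mathcal D$ and every $\varepsilon$ elementary over $L[Z]$, there is $\gamma'\in\mathcal D$ with $\gamma'\varepsilon\in\cP\gamma$. Starting from $\gamma=\id$ and applying this to $\varepsilon_1,\ldots,\varepsilon_m$ in turn, we find $i,j\ge0$ such that
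\[
(t^iX,t^jY)\circ\varphi\in\cP.
\]

The components of $\varphi$ have coefficients in $\cO$. Lemma \ref{divide} therefore removes the $i$ factors $t$ from the first component one at a time. After composing with $\pi$, it removes the $j$ factors from the second. So $\varphi\in\cP_r$ for some $r$. The Jacobian determinant of $\varphi$ is a unit, so $r=0$ and $\varphi\in\cG$.

This proves the equality in the theorem. The statement about $H_1(R)$ follows from it and from Theorem \ref{SU}, because $\Af_1(R)$ consists of tame automorphisms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{four}]
The rings $K[W,Z]_{\mathfrak p}$ in question are the localizations of the principal ideal domain $K(W)[Z]$ at its maximal ideals. By Example \ref{plane}, $\varphi$ is tame over all of them if and only if $\varphi\in\TA_2(K(W)[Z])$. By Theorem \ref{generic}, this is equivalent to $\varphi\in\TA_3(K[W])$. Finally $\TA_3(K[W])\subset\TA_4(K)$ by \eqref{DE}.
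\end{proof}

\section{Concluding Remarks and Questions}

Theorems \ref{gen} and \ref{local} use nothing from the theory of Shestakov and Umirbaev, which is why they hold in every dimension $n\ge3$. They do depend on Lemma \ref{polar}, which fails in positive characteristic. Is tameness a local property for $n\ge3$ over rings that do not contain $\Q$?

Theorem \ref{generic} leaves two natural questions unanswered. Does it hold for regular domains containing $\Q$ of any dimension? And if $R$ is a Dedekind $\Q$-algebra, is an arbitrary element of $\GA_3(R)$ tame whenever it is tame over the fraction field and over every residue field? By Theorem \ref{local}, both questions concern local rings only. For the second, the difficulty is in Lemma \ref{divide}. Two distinct lines in a plane meet in points, whereas two embedded planes in three-space may meet in a singular curve.

\end{document}
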